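\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\T{{\mathbb T}}
\def\EE{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\e{{\mathbf e}}
\def\cc{{\mathfrak c}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}
\noindent
{\Large\bf On the uniqueness in law of distorted Brownian motions}

\bigskip
\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\small{\bf Abstract.}
Dirichlet form methods show that the distorted Brownian motion with weight $\rho$ solves
$dX=dW+\frac{\nabla\rho}{2\rho}(X)\,dt$ from every starting point, even for very singular drifts.
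We determine when this equation characterizes the process. Let $d\ge3$ and let $\rho$ be continuous and strictly positive.
If $\nabla\rho\in L^p_{loc}$ for some $p>d-1$, then uniqueness in law holds from every point among all weak solutions,
with no energy, density or Markov condition.
On the other hand, there is a periodic weight, uniformly as close to $1$ as we wish and with $\nabla\rho\in L^p_{loc}$ for all $p<d-1$,
for which uniqueness in law fails at every starting point. For this weight some solutions escape at non-zero speed with positive probability.
The threshold is therefore $d-1$, and not the scaling exponent $d$.}

\section{Introduction}\label{s1}
Let $d\ge3$, let $E\subset\R^d$ be open and let $\rho$ be a continuous, strictly positive and weakly differentiable function on $E$.
Put $m:=\rho\,dx$. The closure in $L^2(E,m)$ of
\begin{equation}\label{form}
\E(f,g)=\frac12\int_E\nabla f\cdot\nabla g\,dm,\qquad f,g\in C_0^\infty(E),
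\end{equation}
is the Dirichlet form of the distorted Brownian motion (see \cite{AHS}, \cite{FOT}). The corresponding stochastic differential equation is
\begin{equation}\label{sde}
X_t=x+W_t+\int_0^t b(X_s)\,ds,\qquad b:=\frac{\nabla\rho}{2\rho}.
\end{equation}
The general theory yields \eqref{sde} only for quasi-every $x$, and much work has gone into obtaining every $x$.
Albeverio, Kondratiev and R\"ockner \cite{AKR} constructed the process pointwise for $b\in L^p_{loc}$ with $p>d$.
Baur and Grothaus \cite{BG} reached $p>d/2$, $p\ge2$.
Shin and Trutnau \cite{ST} identified the equation through the strict Fukushima decomposition, for Muckenhoupt and other weights.
Their results cover all weights between two positive constants with $\nabla\rho\in L^p_{loc}$, $p>d/2$.

These results say that the process solves the equation. We ask whether the equation determines the process.
For general drifts the answer is governed by scaling.
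Krylov and R\"ockner \cite{KR} treated $p>d$, and their theorem is the source of the uniqueness statement for distorted Brownian motion in \cite{RST}.
Krylov \cite{Kr} proved weak uniqueness for $b\in L^d$.
There are extensions to Kato classes \cite{BC} and Morrey classes (see \cite{Kr2} and the references there), all at or above the critical scaling.
For general $b$ the exponent $d$ cannot be lowered: the drift $-\frac d2\,x/|x|^2$ admits no solution starting at the origin.

In the supercritical range, the uniqueness results that we know of restrict the class of solutions.
Girsanov's theorem applies to solutions with $\int_0^t|b(X_s)|^2ds<\infty$.
Markov uniqueness \cite{RZ} concerns symmetric Markov processes.
Hao and Zhang \cite{HZ} and Gr\"afner and Perkowski \cite{GP} work with limits of approximations or with energy solutions.
An arbitrary weak solution is only known to satisfy $\int_0^t|b(X_s)|\,ds<\infty$, and need not belong to any of these classes.

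We show that for \eqref{sde} the threshold lies at $p=d-1$.
\begin{itemize}
\item If $\nabla\rho\in L^p_{loc}(E)$ for some $p>d-1$, then for every $x\in E$ the distorted Brownian motion is, in law, the only weak solution of \eqref{sde} (Theorem \ref{t;unique}).
\item There is a continuous periodic $\rho$ on $\R^d$, arbitrarily close to $1$, with $\nabla\rho\in L^p_{loc}$ for all $p<d-1$, such that \eqref{sde} has infinitely many laws for every $x$. Under one of them $X_t/t$ has a non-zero limit with positive probability (Theorem \ref{t;nonunique}).
\end{itemize}
The first statement needs no modulus of continuity for $\rho$, and the singularities of $b$ may be dense.
The weight in the second statement satisfies the hypotheses of the existence theorem of \cite{ST}.
The reason for the exponent is geometric.
The points near which an $L^p$ drift is not small after Brownian rescaling form a set of dimension at most $d-p$, and what matters is whether this dimension is smaller than one.

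The proof of uniqueness has two parts.
Solutions $h$ of the elliptic equations associated with \eqref{form} may have unbounded gradients, so that $\int b\cdot\nabla h(X_s)\,ds$ has no a priori meaning.
In Section \ref{s3} we approximate $h$ uniformly by Lipschitz supersolutions whose gradients are small wherever $\nabla\rho$ is large.
They are built scale by scale. At each scale we add superharmonic potentials of segments that are parallel to the current gradient and end at the bad points.
Each segment lowers the slope near its end point by a definite amount. It raises the slope elsewhere only slightly, and these increases add up to a small quantity because $d-p<1$.
In Section \ref{s4} we prove It\^o's inequality for such supersolutions along an arbitrary weak solution.
This uses a truncation argument in the spirit of Brezis and Browder \cite{BB}.

In Section \ref{s5} we construct a periodic weight for which the stationary Fokker--Planck equation has a solution with non-zero mean velocity.
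The superposition principle \cite{Tr} turns it into a solution of \eqref{sde}.
The construction is a form of convex integration. Its thin tubes go back to the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS} and to their concentrated version by Modena and Sz\'ekelyhidi \cite{MS,MS2}, where the exponent $d-1$ also arises from the volume of a tube.
Such methods have given non-uniqueness for diffusion equations and stochastic equations with divergence-free drift (see \cite{MS}, \cite{CO}, \cite{Lu} and the references there).
The mechanism has to be different for a gradient drift, which has mean zero along each closed tube.
Our elementary step changes $\log\rho$ by at most $\eps$ and reduces the error only by a factor $1-\eps/5$.
It can be repeated on disjoint sets, and this keeps the weight continuous.

We do not decide the endpoint $p=d-1$. Nor do we treat $d=2$, discontinuous weights, or pathwise uniqueness.

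\section{Preliminaries and weak existence}\label{s2}
Throughout, $d\ge3$. We write $B_r(x)$ for open Euclidean balls, $B_r:=B_r(0)$, and $aB:=B_{ar}(x)$ if $B=B_r(x)$.
Matrices carry the operator norm. The spaces $L^p$ and the Sobolev spaces $H^{1,p}$ refer to Lebesgue measure unless another measure is indicated.
We consider the conditions

\medskip
\noindent$({\bf H1})$ $E\subset\R^d$ is open, $\rho\in C(E)$ and $\rho>0$ on $E$,

\medskip
\noindent$({\bf H2})_p$ $\rho\in H^{1,p}_{loc}(E)$,

\medskip
\noindent
where $p\ge1$. We fix a finite Borel version $b$ of $\nabla\rho/(2\rho)$.

\subsection{Weak solutions}
\begin{definition}\label{d;weak}
A \emph{weak solution} of \eqref{sde} starting at $x\in E$ consists of a filtered probability space satisfying the usual conditions, an $(\F_t)$-Brownian motion $W$, a stopping time $\zeta>0$ and an adapted process $X$, with the following almost sure properties.
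The path $X$ is continuous and $E$-valued on $[0,\zeta)$, and is at a cemetery point afterwards.
If $\zeta<\infty$, then $X([0,\zeta))$ lies in no compact subset of $E$.
For $t<\zeta$, the integral $\int_0^t|b(X_s)|\,ds$ is finite and \eqref{sde} holds.
\end{definition}

We use the following known existence result.

\begin{prop}\label{p;exist}
Let $E=\R^d$. Suppose $({\bf H1})$, $({\bf H2})_p$ for some $p>d/2$, and $c^{-1}\le\rho\le c$ for some constant $c$.
Then \eqref{form} is associated with a conservative diffusion $((X_t)_{t\ge0},(\P_x)_{x\in\R^d})$ whose transition density has two-sided Gaussian bounds.
Under every $\P_x$ it is a weak solution of \eqref{sde}.
\end{prop}
\begin{proof}
We may assume $p<d$. Apply \cite[Theorem 3.4]{ST} with $\phi\equiv1$. Its hypotheses hold by \cite[Lemma 3.6 (i), (iii)]{ST} with $\alpha=0$.
The Gaussian bounds are Aronson's \cite{Ar}.
\end{proof}

Given a weak solution, we call a pair of bounded stopping times $S\le T<\zeta$ \emph{admissible} if $\int_S^T|b(X_s)|\,ds$ is a bounded random variable.
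The next lemma is all that we know a priori about a solution. It also shows that the choice of the version $b$ is irrelevant.

\begin{lemma}\label{l;occ}
If $(S,T)$ is admissible, then the measure $\mu(A):=\EE\int_S^T1_A(X_s)\,ds$ has a density $u\in L^1(\R^d)$. Moreover $|b|u\in L^1$ and, for some constant $K$,
\begin{equation}\label{transl}
\|u(\cdot+y)-u\|_1\le K|y|\log(e/|y|),\qquad 0<|y|\le1 .
\end{equation}
\end{lemma}
\begin{proof}
Admissibility gives $\int|b|\,d\mu<\infty$. Hence, by It\^o's formula,
\[
\Big|\int\Delta\psi\,d\mu\Big|\le K(\|\psi\|_\infty+\|\nabla\psi\|_\infty),\qquad\psi\in C_b^2(\R^d).
\]
Let $\mu_\tau:=e^{\tau\Delta}\mu$ for $0<\tau\le1$. Taking $\psi=e^{\tau\Delta}f$ with $|f|\le1$ gives $\|\partial_\tau\mu_\tau\|_1\le K\tau^{-1/2}$.
Thus $\mu_\tau$ converges in $L^1$ to a density $u$ of $\mu$, and $\|u-\mu_\tau\|_1\le K\tau^{1/2}$.
The semigroup property gives $\|\partial_\tau\nabla\mu_\tau\|_1\le K/\tau$, so that $\|\nabla\mu_\tau\|_1\le K\log(e/\tau)$.
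Now choose $\tau=|y|^2$.
\end{proof}

\subsection{Auxiliary elliptic estimates}
We put
\[
Lh:=\rho^{-1}\dv(\rho\nabla h),
\]
so that $\frac12L$ is the generator. For $F$ locally bounded, $Lh\le F$ means that $h\in H^{1,2}_{loc}$ and
$\int\rho\nabla h\cdot\nabla\psi\,dx\ge-\int\rho F\psi\,dx$ for all non-negative test functions $\psi$.
The equation $Lh=F$ is understood in the same way, and its solutions are identified with their locally H\"older continuous versions.
The property $Lh\le F$ is local and is preserved by finite minima. By Caccioppoli's inequality it is also preserved by uniform limits.

For a ball $B$, let $\rho_B$ be the mean of $\rho$ over $B$ and set
\[
\omega(B):=\Big(\frac1{|B|}\int_B|\rho-\rho_B|^{2d}\,dx\Big)^{1/(2d)} .
\]
For $Q\in C^2(\overline B)$, let $\widehat Q^B\in Q+H^{1,2}_0(B)$ be the solution of $L\widehat Q^B=\Delta Q$ in $B$.

\begin{lemma}\label{l;pert}
There are $\delta_0\in(0,\frac12)$ and $C$, depending only on $d$, such that the following holds if $|\rho-1|\le\delta_0$ in $B=B_1$.
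\begin{itemize}
\item[(i)] $\|\widehat Q^B-Q\|_\infty\le C\omega(B)\,(\|\nabla Q\|_\infty+\|\Delta Q\|_\infty)$ for all $Q\in C^2(\overline B)$.
\item[(ii)] If $Lv=0$ and $|v|\le1$ in $B$, then there is a harmonic function $v_0$ on $B_{3/4}$ with $|v_0|\le1$ and $|v-v_0|\le C\omega(B)$ there.
\end{itemize}
\end{lemma}
\begin{proof}
(i) We have
\[
\dv\big(\rho\nabla(\widehat Q^B-Q)\big)=(\rho-\rho_B)\Delta Q-\dv\big((\rho-\rho_B)\nabla Q\big).
\]
By \cite[Theorem 8.16]{GT}, a solution with zero boundary values is bounded by a constant times the $L^s$ norms of the data, for any $s>d$. Take $s=2d$.

(ii) If $\delta_0$ is small, Meyers' estimate \cite{Me} gives $\|\nabla v\|_{L^{4d}(B_{3/4})}\le C$.
Let $v_0$ be the harmonic function with the boundary values of $v$ on $\partial B_{3/4}$.
Then $\rho_B\Delta(v-v_0)=\dv((\rho_B-\rho)\nabla v)$. Apply the same theorem with $s=4d/3$.
\end{proof}

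\section{Lipschitz supersolutions}\label{s3}
In this section $d-1<p<d$, and
\begin{equation}\label{small}
\rho\in C(\overline B_1)\cap H^{1,p}(B_1),\qquad|\rho-1|\le\delta .
\end{equation}
In particular $\omega(B)\le2\delta$ for all balls $B\subset B_1$. We fix
\[
\sigma:=\frac{1+d-p}2\in(d-p,1),\qquad\beta:=\frac{\sigma+p-d}{2}>0,\qquad\kappa:=\frac1{10^4d},
\]
and we measure the concentration of $\nabla\rho$ on a ball $B\subset B_1$ of radius $r$ by
\[
\theta(B):=r^{-\sigma}\int_B(1+|\nabla\rho|^p)\,dx .
\]
Four more constants will be chosen in this order: $\Lambda\ge8$ large, and then $\xi$, $q$, $\delta\in(0,\delta_0)$ small.
Each depends only on $d$, $p$ and the preceding ones.
Constants denoted by $C$ depend only on $d$ and $p$, and constants denoted by $C_\Lambda$ depend in addition on $\Lambda$.

\subsection{One change of scale}
\begin{definition}
A \emph{cell} is a tuple $\cc=(B,h,P,G,t,z)$. Here $B\subset B_1$ is a ball of some radius $r$, $h\in H^{1,2}(B)$, $P\in C^2(\overline B)$, $G>0$, $0<t\le1$ and $0\le z\le\sqrt\delta$. We require that in $B$
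\begin{equation}\label{cell}
Lh=\Delta P,\qquad|\nabla P|\le G,\qquad r|D^2P|\le\xi G,\qquad|h-P|\le zGr .
\end{equation}
The \emph{tolerance} of $\cc$ is $\eps_\cc:=\kappa\,q\,t\,G\,r$.
\end{definition}

Thus $P$ is a smooth model for $h$ and $G$ bounds its slope. The number $t$ regulates how much we may change $h$ inside $B$.

Fix a maximal $\frac1{8\Lambda}$-separated subset $\{y_j\}$ of $\overline B_{1/2}$. For a cell with ball $B=B_r(x)$, define
\[
x_j:=x+ry_j,\qquad B^{(j)}:=B_{r/\Lambda}(x_j),\qquad t_j:=\min\Big(1,\;t\,\frac{\theta(B^{(j)})}{\theta(B)}\Big).
\]
The balls $B^{(j)}$ lie in $\frac58B$ and have bounded overlap, and the balls $\frac18B^{(j)}$ cover $\frac12B$. It follows that
\begin{equation}\label{sumt}
t_j\le\Lambda^\sigma t,\qquad\sum_jt_j\le C\Lambda^\sigma t .
\end{equation}
Finally, let $\Theta(y):=64|y|^2-4$.

\begin{lemma}\label{l;step}
One can choose $\Lambda,\xi,q$ and constants $C_1,C_2$ so that the following holds for all sufficiently small $\delta$.
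For every cell $\cc$ there are a function $\tilde h\in C(B)$ and cells $\cc_j=(B^{(j)},h_j,P_j,G_j,t_j,z_j)$ such that
\begin{itemize}
\item[(i)] $\Delta P_j\le\Delta P$ in $B^{(j)}$,
\item[(ii)] $G_j=G\exp\big(\frac q{16}t-\frac q8t_j+C_1(z+\omega(B))\big)$ and $z_j=C_2\,\omega(B)$,
\item[(iii)] $|\tilde h-h|\le\eps_\cc/2$ in $B$, and $\eps_{\cc_j}\le\eps_\cc/12$,
\item[(iv)] $\big|h_j(y)-\tilde h(y)-\eps_{\cc_j}\Theta(\Lambda(y-x_j)/r)\big|\le\eps_{\cc_j}$ for $y\in B^{(j)}$.
\end{itemize}
\end{lemma}
\begin{proof}
About the numbers $t_j\in(0,1]$ we only use \eqref{sumt}. After rescaling we may therefore assume $B=B_1$ and $G=1$. Write $\omega=\omega(B)$.

\smallskip
\emph{Step 1: improving the model.}
The function $v:=h-\widehat P^B$ satisfies $Lv=0$, and $|v|\le z+C\omega$ by Lemma \ref{l;pert} (i).
By Lemma \ref{l;pert} (ii) and interior estimates, there is a harmonic function $v_0$ with
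\begin{equation}\label{v0}
|h-P-v_0|\le C\omega,\qquad|\nabla v_0|+|D^2v_0|\le C_1(z+\omega)\qquad\text{in }\overline B_{5/8}.
\end{equation}
This defines $C_1=C_1(d)$.

\smallskip
\emph{Step 2: lowering the slope.}
Write $\nabla P(0)=\lambda\e$ with $|\e|=1$ and $0\le\lambda\le1$. The function $\Phi(y):=(1+|y|^2)^{-1/2}$ satisfies
\[
\Delta\Phi(y)=-\frac{d+(d-3)|y|^2}{(1+|y|^2)^{5/2}}<0,
\]
and $\Delta\Phi\le-\frac1{20}$ in $B_2$. Define
\[
w(y):=q\sum_it_i\int_0^3\Phi\big(\Lambda(y-x_i+s\e)\big)\,ds .
\]
Each integral is at most $C\Lambda^{-1}\log\Lambda$. Hence \eqref{sumt} gives
\begin{equation}\label{w1}
0\le w\le Cqt\,\Lambda^{\sigma-1}\log\Lambda,\qquad|\nabla w|+|D^2w|\le C_\Lambda qt .
\end{equation}
Let $y\in B^{(j)}$. Keeping only the term $i=j$ and the range $s\le1/\Lambda$, we find
\begin{equation}\label{w2}
\Delta w(y)\le-qt_j\Lambda/20 .
\end{equation}
Since $|y-x_i+3\e|\ge1$ for all $i$, and $\Phi\ge\frac12$ in $B_1$,
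\begin{align*}
\e\cdot\nabla w(y)&=q\sum_it_i\big[\Phi(\Lambda(y-x_i+3\e))-\Phi(\Lambda(y-x_i))\big]\\
&\le Cqt\,\Lambda^{\sigma-1}-qt_j/2 .
\end{align*}
Also $|\nabla P-\lambda\e|\le\xi$ in $B$. If $\lambda\ge\frac12$, we obtain in $B^{(j)}$
\[
|\nabla(P+w)|^2\le1-\frac{qt_j}2+qt\big(C\Lambda^{\sigma-1}+C_\Lambda(\xi+q)\big)\le1-\frac{qt_j}2+\frac{qt}8 .
\]
The last step holds if $\Lambda$ is large, because $\sigma<1$, and if $\xi$ and $q$ are then small.
If $\lambda<\frac12$, then $|\nabla(P+w)|\le\frac12+\xi+C_\Lambda q\le\frac34$. In both cases
\begin{equation}\label{w3}
|\nabla(P+w)|\le1-\frac{qt_j}4+\frac{qt}{16}\qquad\text{in }B^{(j)} .
\end{equation}

\smallskip
\emph{Step 3: the new cells.}
Define $G_j$ by (ii). For small $\delta$ we have $\frac12\le G_j\le2$. Let
\[
\eps_j:=\kappa qt_jG_j/\Lambda,\qquad Q_j(y):=\eps_j\Theta(\Lambda(y-x_j)).
\]
By \eqref{sumt}, $\eps_j\le2\Lambda^{\sigma-1}\eps_\cc\le\eps_\cc/12$ for large $\Lambda$. By the choice of $\kappa$,
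\begin{equation}\label{Q}
|\nabla Q_j|\le qt_j/8,\qquad|D^2Q_j|\le\Delta Q_j\le qt_j\Lambda/20\qquad\text{in }B^{(j)} .
\end{equation}
Set
\[
\tilde h:=h+\widehat w^B,\qquad h_j:=\tilde h+\widehat Q_j^{B^{(j)}},\qquad P_j:=P+v_0+w+Q_j .
\]
Then $Lh_j=\Delta P+\Delta w+\Delta Q_j=\Delta P_j$, and (i) follows from \eqref{w2} and \eqref{Q}.
Adding \eqref{v0}, \eqref{w3} and \eqref{Q} gives
\[
|\nabla P_j|\le1+\frac{qt}{16}-\frac{qt_j}8+C_1(z+\omega)\le G_j .
\]
If $q$ and then $\delta$ are small compared with $\xi$, we also have
\[
\Lambda^{-1}|D^2P_j|\le\xi/\Lambda+C_1(z+\omega)+C_\Lambda q\le\xi/2\le\xi G_j .
\]
Lemma \ref{l;pert} (i), applied in $B$ and after rescaling in $B^{(j)}$, yields
\begin{equation}\label{hats}
|\widehat w^B-w|\le C_\Lambda qt\,\omega,\qquad\big|\widehat Q_j^{B^{(j)}}-Q_j\big|\le C\omega(B^{(j)})\,\eps_j .
\end{equation}
Since $\omega(B^{(j)})\le C_\Lambda\omega$, it follows from \eqref{v0} and \eqref{hats} that $|h_j-P_j|\le C_\Lambda\omega$.
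This is at most $z_jG_j/\Lambda$ if $z_j=C_2\omega$ with a suitable $C_2$ depending only on $d$, $p$ and $\Lambda$.
For small $\delta$ we have $z_j\le2C_2\delta\le\sqrt\delta$. So $\cc_j$ is a cell, with tolerance $\eps_j$.

The second bound in \eqref{hats} gives (iv) for small $\delta$. Finally, by \eqref{w1} and \eqref{hats},
\[
|\tilde h-h|\le qt\,(C\Lambda^{\sigma-1}\log\Lambda+C_\Lambda\delta)\le\kappa qt/2
\]
if $\Lambda$ is large and $\delta$ is small. This completes (iii).
\end{proof}

\subsection{Passage to the limit}
For each cell $\cc$ we fix cells $\cc_j$ as in Lemma \ref{l;step} and call them the children of $\cc$.

\begin{lemma}\label{l;glue}
To every cell $\cc$ one can assign a function $\phi_\cc\in C(\frac12B)$ such that
\begin{equation}\label{glue1}
L\phi_\cc\le\Delta P,\qquad|\phi_\cc-h|\le\eps_\cc\qquad\text{in }\tfrac12B,
\end{equation}
and
\begin{equation}\label{glue2}
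\phi_\cc(y)=\min\big\{\phi_{\cc_j}(y)\;\big|\;y\in\tfrac12B^{(j)}\big\},\qquad y\in\tfrac12B .
\end{equation}
Every $j$ attaining this minimum satisfies $y\in\frac38B^{(j)}$.
\end{lemma}
\begin{proof}
Suppose that continuous functions $\phi_j$ satisfy \eqref{glue1} for the children $\cc_j$, and let $\phi$ be their minimum as in \eqref{glue2}.
We have $\Theta\le-3$ in $B_{1/8}$, $\Theta\ge5$ outside $B_{3/8}$, and $\Theta\ge-4$ everywhere. So Lemma \ref{l;step} (iv) gives
\[
\phi_j<\tilde h\ \text{ in }\tfrac18B^{(j)},\qquad\phi_j>\tilde h\ \text{ in }\tfrac12B^{(j)}\setminus\tfrac38B^{(j)},\qquad\phi_j\ge\tilde h-6\eps_{\cc_j}.
\]
The balls $\frac18B^{(j)}$ cover $\frac12B$. Therefore $\tilde h-\eps_\cc/2\le\phi<\tilde h$, and $|\phi-h|\le\eps_\cc$ by Lemma \ref{l;step} (iii).
Moreover, the minimum at $y$ can only be attained if $y\in\frac38B^{(j)}$.
Hence, near any $y_0\in\frac12B$, the function $\phi$ is the minimum of the fixed finite family $\{\phi_j\,|\,y_0\in\frac12B^{(j)}\}$.
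So $\phi$ is continuous, and $L\phi\le\Delta P$ by Lemma \ref{l;step} (i).

Now put $\phi^0_\cc:=h$ for every cell, and let $\phi^{n+1}_\cc$ be the minimum of the functions $\phi^n_{\cc_j}$.
By induction, every $\phi^n_\cc$ satisfies \eqref{glue1}, and $|\phi^{n+1}_\cc-\phi^n_\cc|\le12^{-n}\eps_\cc$.
The uniform limits $\phi_\cc$ satisfy \eqref{glue1} and \eqref{glue2}. The last assertion follows from the first paragraph.
\end{proof}

\begin{thm}\label{t;super}
There are $\delta,\gamma\in(0,\frac12)$, depending only on $d$ and $p$, with the following property.
Assume \eqref{small}. Let $P\in C^2(\overline B_1)$ and let $h\in H^{1,2}(B_1)$ be a bounded solution of $Lh=\Delta P$.
Then for every $\eps>0$ there are a Lipschitz function $\phi$ on $B_{1/2}$ and a constant $K$ such that
\begin{itemize}
\item[(i)] $L\phi\le\Delta P$ and $|\phi-h|\le\eps$ in $B_{1/2}$,
\item[(ii)] whenever $B_{2r}(y_0)\subset B_{1/2}$, at least one of the following holds:
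\[
\int_{B_r(y_0)}|\nabla\rho|\,dx\le r^{d-1+\gamma},\qquad\text{or}\qquad|\nabla\phi|\le Kr^\gamma\ \text{ a.e. in }B_{2r}(y_0).
\]
\end{itemize}
\end{thm}
\begin{proof}
For $G_0$ large, $\cc^0:=(B_1,h,P,G_0,t_0,\sqrt\delta)$ is a cell for every $t_0\in(0,1]$.
Choose $t_0\le\theta(B_1)$ so small that $\eps_{\cc^0}\le\eps$, and put $\phi:=\phi_{\cc^0}$. Then (i) holds.

Fix $y\in B_{1/2}$. By Lemma \ref{l;glue} there is a chain of cells $\cc^k$, each a child of the preceding one, such that
$\phi(y)=\phi_{\cc^k}(y)$ and $y\in\frac38B^k$ for $k\ge1$. Here $B^k$ is the ball of $\cc^k$, of radius $r_k=\Lambda^{-k}$.
From now on $G_k,t_k,z_k$ denote the parameters of $\cc^k$, and $\theta_k:=\theta(B^k)$, $\omega_k:=\omega(B^k)$.
Constants $K$ may depend on $\cc^0$ and $\rho$, but not on $y$ or $k$. Let
\[
\Psi_k:=\max(\theta_0/t_0,\theta_1,\dots,\theta_k)\ge1 .
\]
We claim that
\begin{equation}\label{decay}
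G_k\le K\Psi_k^{-a},\qquad a:=\frac q{32\log\Lambda}.
\end{equation}

By induction, $t_k=\theta_k/\Psi_k$. If $\Psi_k>\Psi_{k-1}$, then $t_k=1$ and $\Psi_k=\theta_k\le\Lambda\Psi_{k-1}$. Thus
\begin{equation}\label{gain}
\sum_{i=1}^kt_i\ge\frac{\log(\Psi_k/\Psi_0)}{\log\Lambda}.
\end{equation}
Since $|\rho-\rho_{B^i}|\le1$ and $p<2d$, Poincar\'e's inequality gives, for $i\le k$,
\[
\omega_i^{2d}\le Cr_i^{p-d}\int_{B^i}|\nabla\rho|^p\,dx\le C\Lambda^{-2\beta i}\,\Psi_k .
\]
We use this bound when $\Lambda^{2\beta i}\ge\Psi_k$, and the bound $\omega_i\le2\delta$ otherwise. The result is
\begin{equation}\label{loss}
\sum_{i=0}^k\omega_i\le K+\frac{\delta\log\Psi_k}{\beta\log\Lambda}.
\end{equation}
By Lemma \ref{l;step} (ii),
\[
\log G_k\le K-\frac q{16}\sum_{i=1}^kt_i+C_1(1+C_2)\sum_{i=0}^k\omega_i .
\]
Our last requirement on $\delta$ is $C_1(1+C_2)\delta\le q\beta/32$. Then \eqref{gain} and \eqref{loss} imply \eqref{decay}.

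Let $y'\in B_{1/2}$ satisfy $r_{k+1}/8\le|y'-y|<r_k/8$. Then $y'\in\frac12B^i$ for all $i\le k$, so $\phi(y')\le\phi_{\cc^k}(y')$ by \eqref{glue2}.
By \eqref{cell} and \eqref{glue1}, $\phi_{\cc^k}$ differs by at most $2G_kr_k$ from a function with Lipschitz constant $G_k$. Hence
\[
\phi(y')-\phi(y)\le5G_kr_k\le40\Lambda G_k\,|y'-y| .
\]
By \eqref{decay}, and since $y$ is arbitrary, $\phi$ is Lipschitz. As $\Psi_k$ is non-decreasing, we also get
\begin{equation}\label{grad}
|\nabla\phi(y)|\le K\theta_k^{-a}\qquad\text{for all }k\ge0
\end{equation}
if $\phi$ is differentiable at $y$.

Put $\gamma:=\beta\min(a,1/p)$ and suppose that the first alternative in (ii) fails. By H\"older's inequality,
\[
\int_{B_r(y_0)}|\nabla\rho|^p\,dx\ge C^{-1}r^{d-p+p\gamma}\ge C^{-1}r^{\sigma-\beta}.
\]
Let $y\in B_{2r}(y_0)$. Take the largest $k$ with $r_k\ge6r$, or $k=0$ if there is none.
The ball $B^k$ in the chain of $y$ contains $B_r(y_0)$, and $r_k\le6\Lambda r$. So $\theta_k\ge C_\Lambda^{-1}r^{-\beta}$, and \eqref{grad} gives the second alternative.
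\end{proof}

\section{Continuous weights with $p>d-1$: uniqueness}\label{s4}
In this section we assume $({\bf H1})$ and $({\bf H2})_p$ for some $p>d-1$. By decreasing $p$ we may suppose $p<d$.
Let $\delta,\gamma$ be as in Theorem \ref{t;super}, and let $X$ be any weak solution starting at $x$.
We call a ball $B$ with centre $x_0$ \emph{good} if $\overline B\subset E$ and $|\rho/\rho(x_0)-1|\le\delta$ in $B$.
By continuity, every point of $E$ is the centre of arbitrarily small good balls.

\begin{prop}\label{p;ito}
Let $B$ be a good ball, and let $Lh=F$ in a neighbourhood of $\overline B$, where $F$ is H\"older continuous.
Let $(S,T)$ be admissible, with $X([S,T])\subset\frac14\overline B$ on $\{S<T\}$. Then
\[
\EE\big[h(X_T)-h(X_S);\,S<T\big]=\frac12\,\EE\int_S^TF(X_s)\,ds .
\]
\end{prop}
\begin{proof}
By a translation, Brownian scaling and multiplication of $\rho$ by a constant, we may assume $B=B_1$ and \eqref{small}.
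The Newtonian potential of a cut-off of $F$ provides $P\in C^2(\overline B_1)$ with $\Delta P=F$.
Fix $\eps>0$ and take $\phi$ from Theorem \ref{t;super}. Let $u$ be the density from Lemma \ref{l;occ}, which vanishes outside $\overline B_{1/4}$.
It suffices to show
\begin{equation}\label{ineq}
\EE\big[\phi(X_T)-\phi(X_S);\,S<T\big]\le\frac12\int Fu\,dx .
\end{equation}
Indeed, we can then let $\eps\to0$ and repeat the argument with $-h$. Below, constants $K$ may depend on $\phi$.

\smallskip
\emph{Step 1: the first order term.}
Put $g:=2b\cdot\nabla\phi\in L^1(B_{1/2})$. Since $L\phi\le F$, there is a positive Radon measure $\lambda$ on $B_{1/2}$ with
\begin{equation}\label{riesz}
\int\psi\,d\lambda=\int\rho\,(F\psi+\nabla\phi\cdot\nabla\psi)\,dx
\end{equation}
for all test functions $\psi$. As $\nabla\phi$ is bounded, this extends by mollification to continuous, compactly supported $\psi\in H^{1,1}(B_{1/2})$.
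Replacing $\psi$ by $\psi/\rho$, we obtain
\begin{equation}\label{lap}
\Delta\phi=F-g-\rho^{-1}\lambda
\end{equation}
in the sense of distributions.

Let $\eta\ge0$ be an even mollifier supported in $B_1$, and let $\eta_k(y):=2^{kd}\eta(2^ky)$. We claim that
\begin{equation}\label{besov}
|g*\eta_k|\le K2^{k(1-\gamma)}\qquad\text{in }B_{3/8},\quad k\ge5 .
\end{equation}
Let $y_0\in B_{3/8}$ and $r=2^{-k}$. Under the first alternative of Theorem \ref{t;super} (ii), the claim at $y_0$ follows from $|g|\le K|\nabla\rho|$.
Under the second, \eqref{riesz} with a cut-off function gives $\lambda(B_r(y_0))\le Kr^{d-1+\gamma}$. We also have $|\Delta\phi*\eta_k(y_0)|\le Kr^{\gamma-1}$, so the claim follows from \eqref{lap}.

\smallskip
\emph{Step 2: integration against $u$.}
For a function $f$ write $f_k:=f*\eta_k*\eta_k$. We show that
\begin{equation}\label{conv}
\lim_{k\to\infty}\int g_ku\,dx=\int gu\,dx .
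\end{equation}
The right-hand side is finite because $|b|u\in L^1$. For $v$ vanishing outside $\overline B_{1/4}$, put
\[
\|v\|_*:=\|v\|_1+\int_{B_1}\frac{\|v(\cdot+y)-v\|_1}{|y|^{d+1-\gamma}}\,dy .
\]
We have $g_{k+1}-g_k=g*(\eta_{k+1}+\eta_k)*(\eta_{k+1}-\eta_k)$, and $\eta_{k+1}-\eta_k$ has integral zero. So \eqref{besov} gives
\[
\Big|\int(g_{k+1}-g_k)v\,dx\Big|\le K2^{k(d+1-\gamma)}\int_{|y|<2^{-k}}\|v(\cdot+y)-v\|_1\,dy .
\]
Summation over $k$ yields $\sup_{k\ge5}|\int g_kv\,dx|\le K\|v\|_*$.
By \eqref{transl}, $\|u\|_*<\infty$. Hence $\|(u-n)^+\|_*\to0$ as $n\to\infty$, by dominated convergence.
For fixed $n$ we have $\int g_k(u\wedge n)\,dx\to\int g(u\wedge n)\,dx$, since $g_k\to g$ in $L^1(B_{1/4})$.
Finally $\int g(u\wedge n)\,dx\to\int gu\,dx$. This proves \eqref{conv}.

\smallskip
\emph{Step 3: It\^o's formula.}
The function $\phi_k$ is smooth near $\overline B_{1/4}$, and $\Delta\phi_k\le F_k-g_k$ there by \eqref{lap}. Therefore
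\[
\EE\big[\phi_k(X_T)-\phi_k(X_S);\,S<T\big]\le\frac12\int\big(F_k-g_k+2b\cdot\nabla\phi_k\big)u\,dx .
\]
The gradients $\nabla\phi_k$ are uniformly bounded and converge a.e.\ to $\nabla\phi$, so $\int2b\cdot\nabla\phi_k\,u\,dx\to\int gu\,dx$.
Together with \eqref{conv}, this gives \eqref{ineq}.
\end{proof}

Let $D\ni x$ be a bounded open set with smooth boundary and $\overline D\subset E$.
Let $\tau_D$ be the exit time from $D$, and let $X^D$ be the process killed at $\tau_D$.
For $\alpha>0$ and $f\in C_0^\infty(D)$, let $G^D_\alpha f$ be the solution $h\in H_0^{1,2}(D)$ of $\alpha h-\frac12Lh=f$.
It is H\"older continuous on $\overline D$ and vanishes on $\partial D$ (see \cite[Theorem 8.29]{GT}). We set $f$ and $G_\alpha^Df$ equal to zero at the cemetery point.

\begin{lemma}\label{l;res}
For all $s\ge0$,
\begin{equation}\label{res}
\EE\Big[\int_0^\infty e^{-\alpha t}f(X^D_{s+t})\,dt\;\Big|\;\F_s\Big]=G^D_\alpha f(X^D_s).
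\end{equation}
Consequently, the law of $X^D$ depends only on $x$ and on the restriction of $\rho$ to $D$.
\end{lemma}
\begin{proof}
Let $h=G_\alpha^Df$, and let $F=2(\alpha h-f)$, which is H\"older continuous. We show that
\[
M_t:=h(X_{t\wedge\tau_D})-h(x)-\frac12\int_0^{t\wedge\tau_D}F(X_s)\,ds
\]
is a martingale. Let $T$ be a bounded stopping time, let $D'\ni x$ be open with $\overline{D'}\subset D$, and put
\[
T':=T\wedge\tau_{D'}\wedge\inf\Big\{t\;\Big|\;\int_0^t|b(X_s)|\,ds\ge n\Big\}.
\]
Choose finitely many good balls $B^l$ with closures in $D$ such that the balls $\frac18B^l$ cover $\overline{D'}$. Let $8r$ be their smallest radius.
Define $S_0:=0$ and
\[
S_{i+1}:=T'\wedge\inf\{t\ge S_i\;|\;|X_t-X_{S_i}|\ge r\}.
\]
Let $A_{i,l}\in\F_{S_i}$ be the event that $l$ is the first index with $X_{S_i}\in\frac18B^l$.
Apply Proposition \ref{p;ito} in $B^l$ to the pair formed by $S_i$ and the stopping time that equals $S_{i+1}$ on $A_{i,l}$ and $S_i$ elsewhere.
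Summation over $l$ gives $\EE[M_{S_{i+1}}-M_{S_i}]=0$.

By continuity of the paths, $S_i=T'$ eventually. Since $M$ is bounded on bounded time intervals, $\EE M_{T'}=0$.
Letting $n\to\infty$ and $D'\uparrow D$, we get $\EE M_T=0$. So $M$ is a martingale, and \eqref{res} follows by integrating $e^{-\alpha t}$ against $dM_t$.

Now consider two solutions for which $Z=(X^D_{s_1},\dots,X^D_{s_k})$ has the same law, where $0=s_1<\dots<s_k$.
For bounded Borel $\psi$, the right-continuous function $t\mapsto\EE[\psi(Z)f(X^D_{s_k+t})]$ has the Laplace transform $\EE[\psi(Z)G^D_\alpha f(X^D_{s_k})]$.
It is therefore the same for both solutions. By induction on $k$, all finite-dimensional distributions agree.
\end{proof}

\begin{thm}\label{t;unique}
Let $d\ge3$. Suppose $({\bf H1})$ and $({\bf H2})_p$ for some $p>d-1$.
Then for every $x\in E$ equation \eqref{sde} has a weak solution, and any two weak solutions starting at $x$ have the same law.
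These laws form the distorted Brownian motion: for $f\in C_0^\infty(E)$ and $\alpha>0$, the function
$x\mapsto\EE_x\int_0^\zeta e^{-\alpha t}f(X_t)\,dt$ is an $m$-version of $G_\alpha f$, where $(G_\alpha)_{\alpha>0}$ is the resolvent of the closure of \eqref{form}.
\end{thm}
\begin{proof}
Take smooth bounded open sets $D_n\uparrow E$ with $x\in D_1$ and $\overline D_n\subset D_{n+1}$.
Every weak solution has $\tau_{D_n}\uparrow\zeta$, so uniqueness follows from Lemma \ref{l;res}.

For existence, let $\rho_n:=\chi_n\rho+1-\chi_n$, where $\chi_n\in C_0^\infty(E)$, $0\le\chi_n\le1$ and $\chi_n=1$ near $\overline D_n$.
Proposition \ref{p;exist} gives a solution for $\rho_n$, which we stop at $\tau_{D_n}$.
A killed path determines the stopped path, so these laws are consistent by Lemma \ref{l;res}.
Their projective limit is a weak solution with $\zeta=\lim\tau_{D_n}$, once the Brownian motion is continued independently after $\zeta$.
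The last assertion follows from \eqref{res} with $s=0$, because $G^{D_n}_\alpha f\to G_\alpha f$ in $L^2(E,m)$.
\end{proof}

\begin{remark}
(i) The weights of \cite{AKR} and \cite[Section 4]{ST} satisfy $|\nabla\rho|/\rho\in L^p_{loc}(\R^d,m)$ with $p>d$, and are continuous.
Theorem \ref{t;unique} applies on $E=\{\rho>0\}$ to every continuous weight in $H^{1,1}_{loc}$ satisfying this condition with $p>d-1$.

(ii) Let $0<s<1/(d-1)$, and let $V_0$ be a smooth cut-off near the origin of $\sin(|x|^{-s})/\log\log(1/|x|)$.
Then $V_0$ is continuous and $\nabla V_0\in L^p$ for some $p>d-1$. But $V_0$ is not H\"older continuous, and $r^{1-d}\int_{B_r}|\nabla V_0|\,dx\to\infty$ as $r\to0$.
So $\nabla V_0$ lies neither in $L^d$ nor in any critical Morrey class.
The theorem applies to $\log\rho=\sum_kc_kV_0(\cdot-x_k)$ for arbitrary points $x_k$ and $\sum_k|c_k|<\infty$.
\end{remark}

\section{Continuous weights with $p<d-1$: non-uniqueness}\label{s5}
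We work on the torus $\T^d=\R^d/\mathbb Z^d$ and write $\rho=e^V$. The standard basis is $\e_1,\dots,\e_d$.
For integrable vector fields, $Y\equiv Y'$ means that $Y-Y'$ is divergence-free and has mean zero.
Constants $C$ depend only on $d$.

\subsection{A stationary current}
We look for $V$ and $u>0$ with $e^V\nabla u\equiv-\e_1$. This is impossible for smooth functions, since $u$ would then be constant.
We therefore allow an error term. The first lemma reduces an error that points in a fixed direction.

\begin{lemma}\label{l;tube}
Let $V,u,\theta\in C^\infty(\T^d)$ with $V,\theta\ge0$, and let $\e\in\{\pm\e_1,\dots,\pm\e_d\}$.
Let $0<\eps\le1$, $\eta>0$ and $1\le p<d-1$.
Then there are smooth functions $V'\ge V$, $u'\ge u$, $\theta'\ge0$ and a smooth vector field $Y$ such that
\begin{itemize}
\item[(i)] $e^V\nabla u+\theta\e\equiv e^{V'}\nabla u'+\theta'\e+Y$,
\item[(ii)] $V'-V\le\eps$, and $\{V'>V\}$ and $\{\theta'>0\}$ are disjoint subsets of $\{\theta>0\}$,
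\item[(iii)] $\|\theta'\|_1\le(1-\eps/5)\|\theta\|_1$ and $\|V'-V\|_{H^{1,p}}+\|Y\|_1\le\eta$,
\item[(iv)] $\|u'-u\|_{H^{1,1}}+\|u'\nabla V'-u\nabla V\|_1\le C\|\theta\|_1$.
\end{itemize}
\end{lemma}
\begin{proof}
We may assume $\|\theta\|_1>0$ and $\e=\e_1$. Write $x=(x_1,\bar x)$.
Choose smooth $\theta_1$ and $\chi$ with $0\le\theta_1\le\theta$, $\|\theta-\theta_1\|_1\le\eta/2$ and $0\le\chi\le1$, such that $\chi$ is supported in $\{\theta>0\}$ and equals $1$ near the support of $\theta_1$.
Constants $K$ may depend on all these data, but not on the parameters $N,M,\lambda$ introduced below.

\smallskip
\emph{The profiles.}
Fix once and for all smooth $1$-periodic functions $A,k\ge0$ on $\R$ with $A\le1$, $\int_0^1A\ge\frac12$, $\int_0^1k=1$ and $Ak=0$. Then
\[
c:=\int_0^1e^{-\eps A}\le1-\eps/4 .
\]
Let $U$ be the periodic primitive of $e^{-\eps A}-ck$ with minimum $0$. Then $0\le U\le1$ and, since $Ak=0$,
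\begin{equation}\label{ode}
e^{\eps A}\,U'=1-ck .
\end{equation}
Let $\varphi\ge0$ be a smooth function of integral one, compactly supported in the open unit ball of $\R^{d-1}$.
Let $\tilde\varphi$ be smooth with values in $[0,1]$, equal to $1$ on that ball and supported in its double.
For $N\in\N$ and $0<\lambda<1/(4N)$, put
\[
w(\bar x):=(N\lambda)^{1-d}\sum_{y\in N^{-1}\mathbb Z^{d-1}}\varphi\Big(\frac{\bar x-y}\lambda\Big),\qquad
\tilde w(\bar x):=\sum_{y\in N^{-1}\mathbb Z^{d-1}}\tilde\varphi\Big(\frac{\bar x-y}\lambda\Big).
\]
Then $w$ has period $1/N$ and mean one, and $\|\nabla w\|_1\le C/\lambda$.

\smallskip
\emph{The perturbation.}
For $M\in\N$ define
\[
a:=\eps\chi\,\tilde w\,A(Mx_1),\qquad v:=M^{-1}e^{-V}\theta_1w\,U(Mx_1),\qquad\theta':=c\,\theta_1w\,k(Mx_1),
\]
and set $V':=V+a$, $u':=u+v$. Property (ii) is immediate.
Near the support of $\theta_1w$ we have $a=\eps A(Mx_1)$. So \eqref{ode} gives
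\begin{equation}\label{flux}
e^{V'}\nabla v=(\theta_1w-\theta')\e_1+Y_1,\qquad Y_1:=M^{-1}e^{V'}U(Mx_1)\nabla(e^{-V}\theta_1w),
\end{equation}
with $\|Y_1\|_1\le K/(M\lambda)$.

Let $Z:=\nabla\Delta^{-1}(1-w)$. This field depends only on $\bar x$.
The gradient of the Green function of $\T^{d-1}$ is integrable and $\|1-w\|_1\le2$, so scaling gives $\|Z\|_1\le C/N$.
The field $\dv(\theta_1Z)\e_1-\partial_1(\theta_1Z)$ is divergence-free with mean zero. Hence
\[
\theta_1(1-w)\e_1\equiv Y_2:=(\partial_1\theta_1)Z-(Z\cdot\nabla\theta_1)\e_1,\qquad\|Y_2\|_1\le K/N .
\]
Together with \eqref{flux}, this proves (i) with
\[
Y:=(\theta-\theta_1)\e_1-Y_1+Y_2-(e^a-1)e^V\nabla u .
\]

\smallskip
\emph{The choice of parameters.}
We take $N$ large, then $H\ge1$ large, and finally $M$ large, with $\lambda:=H/M$.
The first two choices make $\|Y_2\|_1$ and $\|Y_1\|_1$ as small as we like.
The support of $a$ has measure at most $C(N\lambda)^{d-1}$, and $|\nabla a|\le KM$. Therefore
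\begin{equation}\label{cheap}
\|a\|_{H^{1,p}}^p\le K(NH)^{d-1}M^{p-(d-1)}\to0,\qquad\|v\|_1\le K/M\to0
\end{equation}
as $M\to\infty$. This gives the second bound in (iii).

The non-negative functions $w$ and $w\,k(Mx_1)$ have mean one on every box with sides $M^{-1},N^{-1},\dots,N^{-1}$.
Since $\theta_1$ is Lipschitz, for large $N$ and $M$ we get
\[
\|\theta'\|_1\le c\|\theta\|_1+K(N^{-1}+M^{-1})\le(1-\eps/5)\|\theta\|_1,\qquad\|\theta_1w\|_1\le2\|\theta\|_1 .
\]
By \eqref{flux} and $V'\ge0$, we have $|\nabla v|\le\theta_1w+\theta'+|Y_1|$. Also $|v\nabla a|\le C\theta_1w$, and
\[
u'\nabla V'-u\nabla V=v\nabla a+u\nabla a+v\nabla V .
\]
The last two terms tend to zero in $L^1$ by \eqref{cheap}. This proves (iv).
\end{proof}

The remaining error $\theta'$ lives where $V$ has not been changed. We can thus repeat the step without enlarging $\|V'-V\|_\infty$.

\begin{lemma}\label{l;round}
Let $V\ge0$ and $u$ be smooth functions and let $R$ be a smooth vector field on $\T^d$. Let $\eps,\eta,p$ be as in Lemma \ref{l;tube}.
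Then there are smooth $V',u',R'$ such that
\begin{gather*}
e^V\nabla u+R\equiv e^{V'}\nabla u'+R',\qquad0\le V'-V\le2d\eps,\qquad u'\ge u,\\
\|V'-V\|_{H^{1,p}}+\|R'\|_1\le\eta,\\
\|u'-u\|_{H^{1,1}}+\|u'\nabla V'-u\nabla V\|_1\le C\eps^{-1}\|R\|_1 .
\end{gather*}
\end{lemma}
\begin{proof}
We may assume $\|R\|_1>0$. Write $R=\sum_i(\theta_i^+-\theta_i^-)\e_i$ with the smooth positive functions
\[
\theta_i^\pm:=\tfrac12\Big(\sqrt{R_i^2+\|R\|_1^2}\pm R_i\Big),\qquad\|\theta_i^\pm\|_1\le2\|R\|_1 .
\]
We treat these $2d$ terms one after the other. To each term $\theta\e$ we apply Lemma \ref{l;tube} $n$ times, always to the current $V$, $u$ and to the latest $\theta'$.
By (ii), the $n$ increments of $V$ are positive on pairwise disjoint sets, so their sum is at most $\eps$.
By (iii), the bounds in (iv) add up to at most $5C\eps^{-1}\|\theta\|_1$.
The new error $R'$ consists of $2dn$ fields $Y$ and of $2d$ remainders, each of norm at most $2(1-\eps/5)^n\|R\|_1$.
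Choose $n$ so large that the remainders contribute at most $\eta/2$, and use $\eta/(4dn)$ in place of $\eta$ in each application.
\end{proof}

\begin{prop}\label{p;current}
For every $0<\eps\le1$ there are $V\in C(\T^d)$ and $u\in H^{1,1}(\T^d)$ with
\[
0\le V\le\eps,\qquad V\in\bigcap_{1\le p<d-1}H^{1,p}(\T^d),\qquad u\ge1,\qquad e^V\nabla u\equiv-\e_1 .
\]
Moreover, let $b:=\frac12\nabla V$ and let $\pi$ be the probability measure proportional to $ue^Vdx$. Then $b\in L^1(\pi)$,
\begin{equation}\label{fp}
\int\big(\tfrac12\Delta\psi+b\cdot\nabla\psi\big)\,d\pi=0\quad\text{for all }\psi\in C^\infty(\T^d),\qquad\text{and}\qquad\int b\,d\pi\ne0 .
\end{equation}
\end{prop}
\begin{proof}
Start with $(V_0,u_0,R_0):=(0,1,-\e_1)$ and fix $1\le p_k\uparrow d-1$.
For $k\ge1$, obtain $(V_k,u_k,R_k)$ from the preceding triple by Lemma \ref{l;round}, with the parameters $2^{-k}\eps/(2d)$, $4^{-k}$ and $p_k$.
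Then $e^{V_k}\nabla u_k+R_k\equiv-\e_1$, $\|R_k\|_1\le4^{-k}$, and
\[
\|u_k-u_{k-1}\|_{H^{1,1}}+\|u_k\nabla V_k-u_{k-1}\nabla V_{k-1}\|_1\le C\eps^{-1}2^{-k}.
\]
Hence $V_k\to V$ uniformly and in $H^{1,p}$ for every $p<d-1$, and $u_k\to u$ in $H^{1,1}$.
This proves the first assertion.

The sequence $u_k\nabla V_k$ converges in $L^1$. Passing to an a.e.\ convergent subsequence identifies its limit as $u\nabla V$.
So $b\in L^1(\pi)$, and $u_ke^{V_k}\to ue^V$ in $H^{1,1}$, with
\[
2b\,ue^V=\nabla(ue^V)-e^V\nabla u .
\]
Since $e^V\nabla u$ is divergence-free with mean $-\e_1$, both parts of \eqref{fp} follow.
\end{proof}

\begin{remark}
The function $u$ is a positive non-constant periodic solution of $\dv(\rho\nabla u)=0$, so it is not in $H^{1,2}$.
Solutions of infinite energy were found by Serrin \cite{Se} for a discontinuous coefficient matrix, and by Jin, Maz'ya and Van Schaftingen \cite{JMV} for a continuous one.
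For our purpose the coefficient must be scalar, $u$ must be non-negative, and $u\nabla\rho$ must be integrable.
\end{remark}

\subsection{Solutions with non-zero velocity}
We use the stationary case of the superposition principle \cite[Theorem 2.5]{Tr}.
Let $\mathcal A$ be a diffusion operator on $\R^n$ with Borel coefficients and a non-negative definite diffusion matrix.
Let $\pi$ be a probability measure that integrates the coefficients and satisfies $\int\mathcal A\psi\,d\pi=0$ for all $\psi\in C_0^\infty(\R^n)$.
Then the martingale problem for $\mathcal A$ has a solution on $C([0,1],\R^n)$ all of whose one-dimensional marginals equal $\pi$.

\begin{thm}\label{t;nonunique}
Let $d\ge3$ and $0<\eps\le1$. There is a continuous $\mathbb Z^d$-periodic function $\rho$ on $E=\R^d$, with $1\le\rho\le e^\eps$ and satisfying $({\bf H2})_p$ for all $p<d-1$, such that for every $x\in\R^d$:
\begin{itemize}
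\item[(i)] the distorted Brownian motion is a weak solution of \eqref{sde} with $\zeta=\infty$, and $X_t/t\to0$ in probability as $t\to\infty$,
\item[(ii)] there is a weak solution of \eqref{sde} with $\zeta=\infty$ for which $\lim_{t\to\infty}X_t/t$ exists a.s.\ and is non-zero with positive probability.
\end{itemize}
In particular, \eqref{sde} has infinitely many laws for every starting point.
\end{thm}
\begin{proof}
Let $\rho=e^V$ and $\pi$ be as in Proposition \ref{p;current}, with a periodic version of $b$.
Since $d/2<d-1$, assertion (i) follows from Proposition \ref{p;exist}.

Embed $\T^d$ smoothly in $\R^{2d}$. Push forward $\pi$ and the operator $\frac12\Delta+b\cdot\nabla$, and extend the coefficients by zero.
By \eqref{fp} and $b\in L^1(\pi)$, the superposition principle applies.
The resulting continuous process has marginals $\pi$, so it stays on the torus. Lift it to a continuous process $(X_t)_{t\le1}$ in $\R^d$.
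The coordinate functions and their products agree locally with smooth periodic functions.
Hence $X_t-X_0-\int_0^tb(X_s)\,ds$ is a continuous local martingale with bracket $t\,{\rm Id}$, that is, a Brownian motion. In particular
\begin{equation}\label{speed}
\EE\sup_{t\le1}|X_t-X_0|<\infty,\qquad\EE[X_1-X_0]=\int b\,d\pi\ne0 .
\end{equation}

The measure $\pi$ is equivalent to Lebesgue measure. By conditioning on $X_0$ and using periodicity, we get a measurable family of laws of weak solutions on $[0,1]$, one for a.e.\ starting point $y\in\R^d$.
The position on the torus has law $\pi$ both at time $0$ and at time $1$.
We can therefore concatenate these laws at the integer times. This gives, for a.e.\ $y$, the law $\Q_y$ of a weak solution on $[0,\infty)$.

Under $\int_{[0,1)^d}\Q_y\,\pi(dy)$, the pieces $(X_{n+t}-X_n)_{t\le1}$, $n\ge0$, form a stationary sequence.
By \eqref{speed} and Birkhoff's theorem, $X_t/t$ converges a.s.\ to a limit with non-zero mean.
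So the limit exists $\Q_y$-a.s.\ for a.e.\ $y$, and it is non-zero with positive $\Q_y$-probability for $y$ in a set of positive measure.

Now let $x$ be arbitrary. Run the distorted Brownian motion from $x$ up to time $1$, and continue according to $\Q_{X_1}$.
The law of $X_1$ has a strictly positive density, so this is well defined and gives a weak solution as in (ii).
Its law differs from the one in (i), and all mixtures of the two laws are again laws of weak solutions.
\end{proof}

\begin{remark}
For $d\ge4$ the weight in Theorem \ref{t;nonunique} satisfies $\sqrt\rho\in H^{1,2}_{loc}(\R^d)$. Its generator on $C_0^\infty(\R^d)$ is then Markov unique by \cite{RZ}.
So Markov uniqueness, even together with two-sided Gaussian bounds, does not imply uniqueness in law from any starting point.
\end{remark}

\end{document}
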